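\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmmain}{Main Theorem}
\newtheorem*{cormain}{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\VV}{\mathbf V}
\newcommand{\bx}{\mathbf x}
\newcommand{\res}{{\restriction}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}

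\begin{document}

\begin{center}
{\Large\sc On the number of Ramsey ultrafilters and $P$-points}\\[2ex]
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
{\small {\bf Abstract.} We show that there may be a unique Ramsey ultrafilter, up to isomorphism, while the continuum is arbitrarily large. More generally, the continuum can be any cardinal $\lambda$ of cofinality greater than $\aleph_1$ while the number of Ramsey ultrafilters is any $\kappa\leq\lambda$. We also show that every cardinal is consistently the number of $P$-points. This removes the bound $\aleph_2$ from theorems of Shelah, and contrasts with the restrictions on the number of $Q$-points found by Horvath and \"Ozalp \cite{HO}.}
\end{quote}

\section{Introduction}

In this paper we determine which cardinals can be the number of Ramsey ultrafilters, and which can be the number of $P$-points. Ultrafilters are non-principal ultrafilters on $\omega$, and they are counted up to isomorphism.

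For $Q$-points, the possibilities are scarce. Every finite number can occur \cite{HHO}, but Horvath and \"Ozalp \cite{HO} proved that an infinite number of $Q$-points must equal $2^{\mathfrak d}$ or $2^{\mathfrak c}$. For the other two classes, Shelah built models with a unique Ramsey ultrafilter \cite[Ch.\,VI, \S5]{Sh} and with a unique $P$-point \cite[Ch.\,XVIII, \S4]{Sh}, and his method gives any number $\kappa\leq\aleph_2$. It uses a countable support iteration of length $\omega_2$ that destroys one ultrafilter per step. Consequently it forces $\mathfrak c=\aleph_2$, and it can only dispose of $\aleph_2$ ultrafilters.

With a larger continuum, it is known how to destroy \emph{all} Ramsey ultrafilters (Kunen \cite{Ku}) and even all $P$-points (Chodounsk\'y and Guzm\'an \cite{CG}). To our knowledge, it has been open whether $\mathfrak c>\aleph_2$ is compatible with a finite nonzero number of Ramsey ultrafilters, and whether a cardinal such as $\aleph_\omega$ can be the number of $P$-points. Both questions have positive answers, and the surviving ultrafilters can be chosen freely.

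\begin{thmmain}
Assume \textsf{CH}, and let $\cR$ be any set of Ramsey ultrafilters. Each of the following holds in a proper, ${}^\omega\omega$-bounding, $\aleph_2$-c.c.\ extension in which the members of $\cR$ generate Ramsey ultrafilters and non-isomorphic members remain non-isomorphic.
\begin{enumerate}
\item The continuum is any prescribed infinite cardinal $\lambda=\lambda^{\aleph_1}$, and every $P$-point has a finite-to-one image generated by a member of $\cR$. In particular, every Ramsey ultrafilter is isomorphic to one generated by a member of $\cR$.
\item The continuum is $\aleph_2$, and every $P$-point is isomorphic to one generated by a member of $\cR$.
\end{enumerate}
\end{thmmain}

In (2) there is no bound on $|\cR|$ or on $2^{\aleph_1}$. Under \textsf{CH} there are $2^{\aleph_1}$ Ramsey ultrafilters. By first adding Cohen subsets of $\omega_1$ we therefore obtain the following.

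\begin{cormain}
Assume \textsf{GCH}, and let $\kappa$ be any cardinal, finite or infinite.
\begin{enumerate}
\item For every $\lambda\geq\kappa$ with $\operatorname{cf}(\lambda)>\aleph_1$, there is a cardinal-preserving extension with $\mathfrak c=\lambda$ and exactly $\kappa$ Ramsey ultrafilters.
\item There is a cardinal-preserving extension with exactly $\kappa$ $P$-points.
\end{enumerate}
\end{cormain}

For item (1) of the Main Theorem, we iterate along a partial order in which each coordinate has at most $\aleph_1$ predecessors. Such iterations of perfect set forcing go back to Groszek and Jech \cite{GJ} (see also Kanovei \cite{Ka}). The usual preservation theorem for $P$-points does not apply to them. Laver's Halpern--L\"auchli theorem for infinite products \cite{La} is not sufficient either, since the trees it produces need not be conditions of our iterands. In Section~\ref{sec:HL} we prove a partition theorem that takes its place, and in Section~\ref{sec:large} we carry out the iteration.

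For item (2), proved in Section~\ref{sec:P}, we add a single generic filter that is contained in an isomorphic copy of every unwanted $P$-point, and then destroy that filter. A result on intersecting families shows that the members of $\cR$ survive.

\section{Preliminaries}

Filters contain the cofinite sets. A filter is a \emph{$P$-filter} if it contains a pseudo-intersection of each of its countable subsets, and a \emph{$P$-point} is an ultrafilter that is a $P$-filter. An ultrafilter is \emph{Ramsey} if it contains a homogeneous set for every coloring $[\omega]^2\to2$. By the Jalili-Naini--Talagrand theorem, a filter is non-meager if and only if, for each interval partition, it has a member missing infinitely many of the intervals.

The next two facts are standard (see \cite[Ch.\,4]{BJ} and \cite{Laf}).

\begin{fact}\label{fact:ramsey}
Let $\cU$ be a Ramsey ultrafilter.
\begin{enumerate}[label=(\roman*)]
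\item Every non-principal image of $\cU$ is isomorphic to $\cU$.
\item If $L_n$, $n\in B\in\cU$, are finite intervals with $\min L_n\to\infty$, then they are pairwise disjoint on some set in $\cU$.
\item Suppose that in round $k$, Player I plays $A_k\in\cU$ and Player II picks $m_k\in A_k$. Against any strategy of I, there is a play with $\{m_k:k\in\omega\}\in\cU$.
\end{enumerate}
\end{fact}

\begin{fact}\label{fact:pgame}
Let $\cF$ be a non-meager $P$-filter. Suppose that in round $k$, Player I plays $A_k\in\cF$ and Player II picks a finite $a_k\subseteq A_k$. Against any strategy of I, there is a play with $\bigcup_ka_k\in\cF$.
\end{fact}

\begin{fact}\label{fact:intersection}
An intersection $\bigcap_{j\in\omega}\cW_j$ of $P$-points is a non-meager $P$-filter.
\end{fact}

\begin{proof}
Given $A_0\supseteq A_1\supseteq\ldots$ in the intersection, take pseudo-intersections $Z_j\in\cW_j$ with $Z_j\subseteq A_j$. Then $\bigcup_jZ_j$ is a pseudo-intersection. Given an interval partition, take uncountably many almost disjoint infinite unions of its intervals. One of them belongs to no $\cW_j$.
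\end{proof}

\begin{fact}\label{fact:preserve}
Suppose that the Ramsey ultrafilters $\cU$ and $\cU'$ generate ultrafilters in a proper ${}^\omega\omega$-bounding extension. Then these are Ramsey, and they are isomorphic only if $\cU$ and $\cU'$ are.
\end{fact}

\begin{proof}
They are $P$-points by properness and $Q$-points by bounding. Suppose that a permutation $\pi$ maps the first to the second. By bounding, there is a finite-to-one $r$ in the ground model with $|r(\pi(n))-r(n)|\leq1$ for all $n$. The difference $r\circ\pi-r$ is constant on a set in $\cU$, so $r(\cU')$ is a translate of $r(\cU)$. Now apply Fact~\ref{fact:ramsey}(i) in the ground model.
\end{proof}

\section{A partition theorem for infinite products}\label{sec:HL}

Let $X_i=2^{[i,\omega)}$ and $X=\prod_{i\in\omega}X_i$. If $x$ lies in a product of copies of the spaces $X_i$, then $x\res l$ denotes the restriction of all its components to the positions below $l$. The indexing is chosen so that $x\res l$ consists of finitely many bits. We write $\mu$ for the uniform measure on any such product.

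Throughout this section, $\cU$ is a Ramsey ultrafilter and $D_m\subseteq X$, $m\in\omega$, are clopen sets with $\lim_{m\to\cU}\mu(D_m)>0$.

\begin{thm}\label{thm:HL}
There are a set $\{m_0<m_1<\ldots\}\in\cU$, an interval partition $\langle I_k:k\in\omega\rangle$, and continuous injections $\psi_{i,K}:2^\omega\to X_i$, for $i\in\omega$ and $K\subseteq\omega$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item If $\eta$ and $\eta'$ differ exactly at $j$, then $\psi_{i,K}(\eta)$ and $\psi_{i,K}(\eta')$ differ at an odd number of positions in $I_{i+j}$, at an even number of positions in each $I_k$ with $i+j<k\in K$, and nowhere else.
\item If $k\in K_i$ and $x_i\in\ran\psi_{i,K_i}$ for every $i$, then $\langle x_i:i\in\omega\rangle\in D_{m_k}$.
\end{enumerate}
\end{thm}

The point is that each coordinate may choose its own set $K_i$. Since the $D_m$ are clopen, (b) reduces to statements about finite sequences, and so it remains true in generic extensions.

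\begin{defn}
A \emph{pattern} is a sequence $T=\langle T_i:i\in\omega\rangle$ of disjoint nonempty finite sets, almost all of them singletons. Let $X^T=\prod_iX_i^{T_i}$.
\begin{itemize}
\item A \emph{transversal} $e$ picks one vertex from each $T_i$. It gives a projection $x\mapsto x_e$ from $X^T$ to $X$. Let $E_m^T$ be the set of $x\in X^T$ such that $x_e\in D_m$ for all transversals $e$.
\item A \emph{configuration of height $l$} on $T$ is an object $t=x\res l$ with $x\in X^T$. Its \emph{weight} is $a(t)=\lim_{m\to\cU}\mu(E^T_m\mid x\res l=t)$.
\item A random element $\bx$ of $X^T$ is \emph{$C$-admissible} if the law of $\bx_e$ is at most $C\mu$ for every transversal $e$.
\end{itemize}
\end{defn}

Admissibility allows arbitrary correlations between the vertices of a single $T_i$. The next lemma says that weights converge uniformly in these correlations. Its proof uses the Hilbert space form of hypergraph regularity (cf.\ \cite{ES}).

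\begin{lem}\label{lem:converge}
For all $T$, $C$ and $\eps>0$ there is $l_0$ such that
\[\EE\,|a(\bx\res l)-a(\bx\res l')|\leq\eps\]
for all $l,l'\geq l_0$ and all $C$-admissible $\bx$.
\end{lem}

\begin{proof}
By merging a tail of the singletons into one variable, we regard $X^T$ as a product of finitely many variables. Consider uniformly bounded sequences $f=\langle f_m\rangle$ of locally constant real functions on $X^T$. Put
\[\langle f,g\rangle=\lim_{m\to\cU}\int f_mg_m\,d\mu,\qquad f^l(x)=\lim_{m\to\cU}\EE_\mu(f_m\mid x\res l),\]
and $\|f\|=\langle f,f\rangle^{1/2}$. Call $f$ \emph{tame} if $\EE|f^l(\bx)-f^{l'}(\bx)|\to0$ as $l,l'\to\infty$, uniformly for $C$-admissible $\bx$. The tame sequences form a vector space.

Let $\mathcal E$ be a family of nonempty subsets of transversals that contains the singletons and is closed under nonempty subsets. We show by induction on $|\mathcal E|$ that $f=\prod_{e\in\mathcal E}f_e$ is tame whenever each sequence $f_e$ depends only on the variables in $e$. The indicators of the sets $E^T_m$ have this form, so this proves the lemma.

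If $\mathcal E$ consists of singletons, then $f^l=\prod_ef_e^l$ by independence. Each $\langle f_e^l:l\in\omega\rangle$ is a bounded martingale, and hence is Cauchy in $L^1(\mu)$. Admissibility then implies that $f$ is tame.

Otherwise, choose a maximal $e\in\mathcal E$ with $|e|\geq2$ and write $f=f_eg$. We may assume $|g|\leq1$. Let $H$ be the linear span of all products of sequences depending on proper subsets of $e$. Choose $h_j\in H$ converging, in the Hilbert space completion, to the orthogonal projection of $f_e$ onto the closure of $H$. Then $\langle h_j\rangle$ is Cauchy, and
\[\gamma_j:=\sup\{|\langle f_e-h_j,h\rangle|:h\in H,\ \|h\|\leq1\}\to0.\]

Fix a configuration $t$ of height $l$, and identify it with its cylinder. If the variables outside $e$ are fixed, then $g_m1_t$ becomes a product of functions of proper subsets of $e$. This uses that $e$ is maximal and $|e|\geq2$. For each $m$, fix the outside variables so as to maximize the absolute value of the integral of $(f_e-h_j)_mg_m1_t$ over the variables in $e$. This shows that $|f^l-(h_jg)^l|\leq\gamma_j/\mu(t)$ on $t$. Hence, for each fixed $l$, we have $(h_jg)^l\to f^l$ uniformly as $j\to\infty$.

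The function $|h_{j'}-h_j|^l$ depends only on the variables in $e$. So, for all $l$ and all $C$-admissible $\bx$,
\[\EE|f^l(\bx)-(h_jg)^l(\bx)|\leq\limsup_{j'}\EE\,|h_{j'}-h_j|^l(\bx)\leq C\limsup_{j'}\|h_{j'}-h_j\|.\]
The right-hand side is independent of $l$ and $\bx$, and tends to $0$ as $j\to\infty$. Each $h_jg$ is tame by the induction hypothesis for $\mathcal E\setminus\{e\}$. Therefore $f$ is tame.
\end{proof}

Let $t$ be a configuration of height $n$, and let $z\in X$ and $l\geq n$. We denote by $t[z,l]$ the configuration of height $l$ obtained by appending $z_i\res[n,l)$ to $t_v$, for all $i$ and all $v\in T_i$. Call $t$ \emph{positive} if
\[\limsup_{l\to\infty}\int a(t[z,l])\,d\mu(z)>0.\]
We build our trees while maintaining positivity, in the spirit of the density argument of Todorcevic and Tyros \cite{TT}.

Let $T^k$ be the pattern in which $T^k_i$ is a copy of the set of functions $[i,k)\to2\times2$. Thus $T^k_i$ is a singleton for $i\geq k$. For $i\leq k$, each $v\in T_i^k$ has four successors $v^\frown(b,o)\in T_i^{k+1}$. For $i>k$ we identify $T_i^{k+1}$ with $T_i^k$.

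\begin{lem}\label{lem:step}
Let $t$ be a positive configuration on $T^k$ of height $n\geq k$. For $\cU$-many $m$, there is a positive configuration $t'$ on $T^{k+1}$, of some height $n'>n$, such that:
\begin{enumerate}[label=(\roman*)]
\item $t'_v\supseteq t_v$ for $v\in T^k_i$ with $i>k$, and $t'_{v^\frown(b,o)}=t_v\cup w(v,b,o)$ for $v\in T_i^k$ with $i\leq k$, where $w(v,b,o)\in2^{[n,n')}$;
\item the word $w(v,b,o)$ has parity $b$, and $w(v,b,0)$ depends only on $i$ and $b$;
\item if a transversal $e$ of $T^{k+1}$ has last entry $o=1$ at every $i\leq k$, then the cylinder of $t'_e$ is contained in $D_m$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\tilde t$ be the configuration on $T^{k+1}$ that copies each $t_v$ to the successors of $v$. Replacing one $T_i$ by four copies of itself replaces the event $E_m^T$ by the intersection of four events that are independent and equiprobable given the other variables. Applying Jensen's inequality $k+1$ times gives $a(\tilde t[z,l])\geq a(t[z,l])^{4^{k+1}}$. Hence $\tilde t$ is positive.

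Fix $\delta>0$ with $\int a(\tilde t[z,l])\,d\mu(z)>\delta$ for infinitely many $l$. Choose such an $l=l_0>n$ that is large enough for Lemma~\ref{lem:converge}, applied to $T^{k+1}$, $C=2^{n^2}$ and $\eps=\delta^2/3$. For $\cU$-many $m$, every configuration $s$ of height $l_0$ satisfies
\[\mu(E_m^{T^{k+1}}\mid s)\geq a(s)-\eps.\]
Fix such an $m$, and choose $n'>l_0$ so that membership in $D_m$ depends only on the positions below $n'-1$.

Let $z\in X$ be uniformly random. Define a random $\bx$ extending $\tilde t$ by appending $z_i\res[n,\omega)$ at every vertex of $T_i^{k+1}$, and then making two changes at each vertex $v^\frown(b,o)$ with $i\leq k$:
\begin{itemize}
\item if $o=1$, replace the bits in $[l_0,n'-1)$ by new independent uniform bits;
\item reset the bit at $n'-1$ so that the word on $[n,n')$ has parity $b+z_i(n'-1)$.
\end{itemize}
Each $\bx_e$ is uniformly distributed on the cylinder of $\tilde t_e$, so $\bx$ is $C$-admissible.

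Let $\mathbf s=\bx\res l_0=\tilde t[z,l_0]$, and let $\Gamma$ be the event that $\bx\res n'$ satisfies (iii). Given $\mathbf s$, the bits in $[l_0,n'-1)$ at the vertices relevant to (iii) are independent and uniform. Thus $\Pr(\Gamma\mid\mathbf s)\geq a(\mathbf s)-\eps$. For every $l\geq n'$ we obtain
\[\EE\bigl(1_\Gamma\,a(\bx\res l)\bigr)\geq\EE\bigl(1_\Gamma\,a(\mathbf s)\bigr)-\eps\geq\EE\bigl(a(\mathbf s)^2\bigr)-2\eps\geq\delta^2/3.\]
Now $\bx\res l=(\bx\res n')[z,l]$, and the bits of $z$ from position $n'$ on are independent of $\bx\res n'$. Therefore one of the finitely many values $t'$ that $\bx\res n'$ takes on $\Gamma$ is positive. After exchanging the labels $b=0$ and $b=1$ in those $T_i^{k+1}$ where this is needed, $t'$ satisfies (i)--(iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HL}]
The empty configuration $t^0$ on $T^0$ is positive, since all the relevant integrals equal $\lim_{m\to\cU}\mu(D_m)$. Lemma~\ref{lem:step} describes a strategy for Player I in the game of Fact~\ref{fact:ramsey}(iii). Hence there are $\{m_0<m_1<\ldots\}\in\cU$ and configurations $t^k$ on $T^k$, of heights $0=n_0<n_1<\ldots$, such that $t^{k+1}$ is obtained from $t^k$ and $m_k$ as in the lemma. Let $I_k=[n_k,n_{k+1})$.

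Given $i$, $K$ and $\eta$, put $v(k)=(\eta(k-i),1_K(k))$ for $k\geq i$, and let
\[\psi_{i,K}(\eta)=\bigcup_{k\geq i}t^k_{v\res[i,k)}.\]
For $k\geq i$, this sequence has parity $\eta(k-i)$ on $I_k$, so $\psi_{i,K}$ is injective. Clause (ii) gives (a), and clause (iii) gives (b).
\end{proof}

\section{Ramsey ultrafilters with a large continuum}\label{sec:large}

In this section we prove item (1) of the Main Theorem. The ground model $\VV$ satisfies \textsf{CH} and $\lambda=\lambda^{\aleph_1}$, and we may assume that $\cR$ is closed under isomorphism. In any extension of $\VV$, call a $P$-point \emph{unwanted} if none of its finite-to-one images includes a member of $\cR$.

\subsection{The iterands}

The following forcing is related to the one Shelah used in \cite{Sh407}. Let $\cW$ be an ultrafilter or, as a default value, $\cW=\mathcal P(\omega)$.

\begin{defn}
For $\varphi:2^\omega\to2^\omega$, let $A_k(\varphi)$ be the set of those $m$ such that $\varphi(\eta)(m)\neq\varphi(\eta')(m)$ whenever $\eta$ and $\eta'$ differ exactly at $k$. The forcing $\QQ(\cW)$ consists of the continuous injections $\varphi$ with $A_k(\varphi)\in\cW$ for all $k$. It is preordered by inclusion of ranges.

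For $s\in2^n$, let $(\varphi*s)(\eta)=\varphi(s^\frown\eta)$. We write $\varphi'\leq_n\varphi$ if there is a single continuous injection $\psi$ such that $\varphi'*s=(\varphi*s)\circ\psi$ for all $s\in2^n$.
\end{defn}

The map sending $\eta$ to its sequence of partial sums modulo $2$ is a largest condition. The conditions $\varphi*s$, $s\in2^n$, form a maximal antichain below $\varphi$. The generic real is the unique point lying in the ranges of all conditions in the generic filter. Each $\leq_n$ is transitive and is implied by $\leq_{n+1}$.

\begin{lem}\label{lem:single}~
\begin{enumerate}[label=(\roman*)]
\item If $s\in2^n$ and $\rho\leq\varphi*s$, then there is $\varphi'\leq_n\varphi$ with $\varphi'*s=\rho$.
\item Suppose that $n_0<n_1<\ldots$ and that, for all large $j$, we have $\varphi_{j+1}\leq_{n_j}\varphi_j$ and $\varphi_{j+1}(\eta)\res j$ depends only on $\eta\res n_j$. Then the $\varphi_j$ converge uniformly to a condition $\varphi$ with $\varphi\leq_{n_j}\varphi_j$ for these $j$.
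\end{enumerate}
\end{lem}

\begin{proof}
(i) Write $\rho=(\varphi*s)\circ\psi$, and let $\varphi'*t=(\varphi*t)\circ\psi$ for all $t\in2^n$. For $k<n$ we have $A_k(\varphi')\supseteq A_k(\varphi)$. On the set $A=\bigcap_{k<n}A_k(\varphi)$, the sequence $\varphi'(t^\frown\eta)$ is either $\rho(\eta)$ or its complement, depending only on $t$. Hence $A_{n+k}(\varphi')\supseteq A\cap A_k(\rho)$.

(ii) For $j'>j$ we have $\varphi_{j'}(\eta)\res j=\varphi_{j+1}(\eta)\res j$, so the limit $\varphi$ exists. For $s\in2^{n_j}$, the range of $\varphi*s$ is contained in that of $\varphi_j*s$, so $\varphi$ is injective. The map $(\varphi_j*s)^{-1}\circ(\varphi*s)$ is a limit of maps that do not depend on $s$. Finally, $A_k(\varphi)\supseteq A_k(\varphi_j)$ for $k<n_j$.
\end{proof}

The next lemma is the reason for clause (a) of Theorem~\ref{thm:HL}. Suppose that the maps $\psi_{i,K}$ are given by that theorem in $\VV$, for some $\cU\in\cR$, and let
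\[\cU'=\{K\subseteq\omega:\{m_k:k\in K\}\in\cU\}\in\cR.\]
When composing a condition with $\psi_{i,K}$, we identify its domain with $X_i$ by shifting the positions.

\begin{lem}\label{lem:compose}
In an ${}^\omega\omega$-bounding extension of $\VV$, let $\cW$ be an unwanted $P$-point and let $\varphi\in\QQ(\cW)$. For every $i\in\omega$ and every finite $a\subseteq\omega$, there is $K\in\cU'$ with $a\subseteq K$ and $\varphi\circ\psi_{i,K}\in\QQ(\cW)$.
\end{lem}

\begin{proof}
Let $k(m)$ be the largest $k\leq m$ such that $m\in A_l(\varphi)$ for all positions $l<\min I_k$. No fiber of this function is in $\cW$, so it is finite-to-one on some $Y\in\cW$. Choose $h(k)\geq k$ so that, for $m\in Y$ with $k(m)=k$, the value $\varphi(x)(m)$ depends only on the positions up to $\max I_{h(k)}$.

Take an interval partition $\langle P_r\rangle\in\VV$ with $h[P_r]\subseteq P_r\cup P_{r+1}$, and a set $\{c_r:r\in\omega\}\in\cU'$ with $c_r\in P_r$. For $k(m)\in P_r$, put $f_0(m)=c_r$ and $f_1(m)=c_{r+1}$. Both maps are finite-to-one on $Y$. Since $\cW$ is unwanted, there is $K_0\subseteq\{c_r:r\in\omega\}$ in $\cU'$ with
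\[Y':=Y\setminus(f_0^{-1}[K_0]\cup f_1^{-1}[K_0])\in\cW.\]

Let $K=K_0\cup a$ and fix $j$. For almost all $m\in Y'$, we have $k(m)>i+j$ and the interval $[k(m),h(k(m))]$ misses $K$. Fix such an $m$, and let $\eta,\eta'$ differ exactly at $j$. By (a), the points $\psi_{i,K}(\eta)$ and $\psi_{i,K}(\eta')$ agree on $I_{k(m)}\cup\ldots\cup I_{h(k(m))}$ and differ at an odd number of earlier positions. Each of these positions flips the value of $\varphi$ at $m$. Hence $Y'\subseteq^*A_j(\varphi\circ\psi_{i,K})$.
\end{proof}

\subsection{The iteration}

By recursion on $\alpha<\lambda$, we choose sets $M_\alpha\subseteq\alpha$ of size at most $\aleph_1$ and names $\dot\cW_\alpha$. A set $J\subseteq\lambda$ is \emph{closed} if $M_\alpha\subseteq J$ for all $\alpha\in J$. We require that $M_\alpha$ is closed, and that $\dot\cW_\alpha$ is a $\PP_{M_\alpha}$-name for either an unwanted $P$-point or $\mathcal P(\omega)$.

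For closed $J$, the forcing $\PP_J$ consists of the functions $p$ with countable domain contained in $J$ such that each $p(\alpha)$ is a $\PP_{M_\alpha}$-name for an element of $\QQ(\dot\cW_\alpha)$. Missing coordinates are read as the largest condition. We put $q\leq p$ if $q\res M_\alpha\Vdash q(\alpha)\leq p(\alpha)$ for all $\alpha$. Let $\PP=\PP_\lambda$, and let $\dot x_\alpha$ name the generic real at $\alpha$.

If $J$ is closed and $r\leq p\res J$ in $\PP_J$, then $r\cup p\res(\lambda\setminus J)$ extends both $r$ and $p$. So $\PP_J$ is a complete subforcing of $\PP$. The lemmas of this subsection hold for every $\PP_J$, however the parameters are chosen. We specify the choice at the end.

We use fusion as in \cite{BL}. For finite $F\subseteq\dom p$ and $\sigma\in(2^n)^F$, the condition $p*\sigma$ is obtained by replacing $p(\alpha)$ with $p(\alpha)*\sigma(\alpha)$ for $\alpha\in F$. For fixed $F$ and $n$, these conditions form a maximal antichain below $p$. We write $q\leq_{F,n}p$ if $q\leq p$ and $q\res M_\alpha\Vdash q(\alpha)\leq_np(\alpha)$ for all $\alpha\in F$. In that case $q*\sigma\leq p*\sigma$ for every $\sigma\in(2^n)^F$.

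Note also that $p$ forces $u\subseteq\dot x_\alpha$ if and only if $p\res M_\alpha$ forces that every point of $\ran p(\alpha)$ extends $u$.

\begin{lem}\label{lem:fusion}~
\begin{enumerate}[label=(\roman*)]
\item If $D$ is open dense, then there is $q\leq_{F,n}p$ with $q*\sigma\in D$ for all $\sigma\in(2^n)^F$.
\item Suppose that $p_{j+1}\leq_{F_j,n_j}p_j$, where $n_0<n_1<\ldots$ and the $F_j$ increase to $\bigcup_j\dom p_j$. Suppose also that $p_{j+1}*\sigma$ decides $\dot x_\alpha\res j$ for all $\alpha\in F_j$ and $\sigma\in(2^{n_j})^{F_j}$. Then there is $q$ with domain $\bigcup_jF_j$ such that $q\leq_{F_j,n_j}p_j$ for all $j$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) It suffices to treat one $\sigma$ at a time. Take $r\leq p*\sigma$ in $D$, and define the name $q(\alpha)$ by cases. If $r\res M_\alpha$ is not in the generic filter, it is $p(\alpha)$. Otherwise, it is $r(\alpha)$ for $\alpha\notin F$, and for $\alpha\in F$ it is a condition $\varphi'\leq_np(\alpha)$ with $\varphi'*\sigma(\alpha)=r(\alpha)$, given by Lemma~\ref{lem:single}(i). Then $q\leq_{F,n}p$, and $q*\sigma\leq r$ by induction on the coordinates.

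(ii) Define $q(\alpha)$ by recursion. Inductively, $q\res M_\alpha$ extends every $p_j\res M_\alpha$. It therefore forces that the sequence $\langle p_j(\alpha)\rangle$ satisfies the hypothesis of Lemma~\ref{lem:single}(ii) at all $j$ with $\alpha\in F_j$. Let $q(\alpha)$ name the limit.
\end{proof}

Say that $p$ \emph{reads} a name for a ground model object if, for some $F$ and $n$, every $p*\sigma$ with $\sigma\in(2^n)^F$ decides it. Call $p$ \emph{continuous} if it reads $\dot x_\alpha\res j$ for all $\alpha\in\dom p$ and all $j$. By Lemma~\ref{lem:fusion}, the continuous conditions that read countably many given names are dense.

Let $\dot\eta^p=\langle p(\alpha)^{-1}(\dot x_\alpha):\alpha\in\dom p\rangle$. Below $p$, this sequence determines which conditions $p*\sigma$ are in the generic filter. Hence, if $p$ reads every digit of a real, it forces that real to be a ground model continuous function of $\dot\eta^p$.

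\begin{lem}\label{lem:basic}~
\begin{enumerate}[label=(\roman*)]
\item Each $\PP_J$ is proper and ${}^\omega\omega$-bounding.
\item If $|J|\leq\aleph_1$, then $\PP_J$ has a dense subset of size at most $\aleph_1$ and forces \textsf{CH}.
\item Among any $\aleph_2$ conditions, infinitely many have a common lower bound. In particular, $\PP$ is $\aleph_2$-c.c.
\item $\PP$ forces $\mathfrak c=\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) A condition leaves only finitely many values for a name that it reads. This gives bounding. For properness, let $N$ be a countable elementary submodel. Read all names for ordinals in $N$ by a fusion sequence whose terms lie in $N$.

(ii) The \emph{diagram} of $p$ is the set of triples $(\sigma,\alpha,u)$ with $\alpha\in\dom p$ and $p*\sigma\Vdash u\subseteq\dot x_\alpha$. We claim that continuous conditions $p,q$ with the same domain and diagram are equivalent.

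We show by induction on $\alpha$ that $p\res M_\alpha$ forces $p(\alpha)=q(\alpha)$. By the induction hypothesis, $(p*\sigma)\res M_\alpha$ and $(q*\sigma)\res M_\alpha$ are equivalent for all $\sigma$. Let $G\ni p\res M_\alpha$ be generic for $\PP_{M_\alpha}$, and fix $\eta\in2^\omega$ and $j$. Take $F\ni\alpha$ and $n$ witnessing that $p$ reads $\dot x_\alpha\res j$. Take $\sigma$ with $\sigma(\alpha)=\eta\res n$ and $(p*\sigma)\res M_\alpha\in G$. Then both $p(\alpha)(\eta)\res j$ and $q(\alpha)(\eta)\res j$ equal the $u\in2^j$ for which $(\sigma,\alpha,u)$ is in the diagram. This proves the claim.

By \textsf{CH} there are at most $\aleph_1$ domains and diagrams. Each real in the extension is given by one of these together with a continuous function, so \textsf{CH} persists.

(iii) By \textsf{CH}, we may assume that the domains of the conditions $p_\xi$ form a $\Delta$-system. Let $J$ be a closed set of size at most $\aleph_1$ containing the root. After discarding $\aleph_1$ conditions, each domain meets $J$ exactly in the root. By (ii), some $r\in\PP_J$ extends $p_\xi\res J$ for all $\xi$ in a countably infinite set. The union of $r$ and the corresponding $p_\xi\res(\lambda\setminus J)$ is a common lower bound.

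(iv) Counting as in (ii) gives $\mathfrak c\leq\lambda^{\aleph_0}=\lambda$. For $\alpha<\beta$, any condition has two extensions that agree below $\beta$, decide $\dot x_\alpha\res j$, and give different values to $\dot x_\beta\res j$, for some $j$. Thus the generic reals are distinct.
\end{proof}

By (ii), there are at most $\lambda^{\aleph_1}=\lambda$ pairs $(J,\dot\cW)$ eligible to be $(M_\alpha,\dot\cW_\alpha)$, up to equivalence of names. Since $\operatorname{cf}(\lambda)>\aleph_1$, each such $J$ is bounded in $\lambda$. We choose the parameters by bookkeeping, so that every eligible pair is used $\lambda$ times.

\subsection{Preserving the members of $\cR$}

\begin{thm}\label{thm:preserve}
Every $\cU\in\cR$ generates an ultrafilter in the extension by $\PP$.
\end{thm}

\begin{proof}
Let $\dot A$ name a subset of $\omega$. Below any given condition, find $p$ that reads each digit of $\dot A$ and has infinite domain $S=\{\alpha_i:i\in\omega\}$. Identify the copy of $2^\omega$ at $\alpha_i$ with $X_i$. There are clopen sets $D_m\subseteq X$ such that $p$ forces $m\in\dot A\leftrightarrow\dot\eta^p\in D_m$. Replacing $\dot A$ by its complement if necessary, we have $\lim_{m\to\cU}\mu(D_m)>0$. Apply Theorem~\ref{thm:HL}, and define $\cU'$ as above.

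Say that a condition \emph{follows $K$ at $\alpha_i$} if it forces that $\dot x_{\alpha_i}\in\ran(p(\alpha_i)\circ\psi_{i,K'})$ for some $K'\supseteq K$ in $\VV$. This persists when the condition is strengthened or $K$ is shrunk. If $r\leq p$ follows some $K\in\cU'$ at every point of $S$, then $r$ forces $\{m_k:k\in K\}\subseteq\dot A$, by clause (b). So the theorem follows from the case $\beta=0$, $\gamma=\lambda$ of the next claim.

\begin{claim}
Let $\beta\leq\gamma\leq\lambda$, and let $q\in\PP_\beta$ extend $p\res\beta$. Let $F\subseteq\dom q$ and $a\subseteq\omega$ be finite, and let $n\in\omega$. There are $r\in\PP_\gamma$ and $K\in\cU'$ such that $r\leq p\res\gamma$, $r\leq_{F,n}q$, $a\subseteq K$, and $r$ follows $K$ at every point of $S\cap[\beta,\gamma)$.
\end{claim}

We argue by induction on $\gamma$. If $\beta=\gamma$ there is nothing to prove. If $S\cap\gamma\subseteq\gamma'$ for some $\gamma'\in[\beta,\gamma)$, the induction hypothesis for $\gamma'$ suffices. Two cases remain.

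Suppose that $\gamma=\alpha_i+1$. Take $r_0\in\PP_{\alpha_i}$ and $K_0$ from the induction hypothesis. By Lemma~\ref{lem:compose}, there is a $\PP_{M_{\alpha_i}}$-name $\dot K$ for an element of $\cU'$ containing $a$, such that $p(\alpha_i)\circ\psi_{i,\dot K}$ is forced to be a condition. (For the default value $\mathcal P(\omega)$, any $K$ works.) By Lemma~\ref{lem:fusion}(i), some $r_1\leq_{F,n}r_0$ in $\PP_{\alpha_i}$ leaves only finitely many values for $\dot K$. Let $K$ be the intersection of these values with $K_0$. Extend $r_1$ to $r$ by setting $r(\alpha_i)=p(\alpha_i)\circ\psi_{i,\dot K}$.

Now suppose that $\gamma$ is the limit of $\beta=\beta_0<\beta_1<\ldots$. We describe a strategy for Player I in the game of Fact~\ref{fact:ramsey}(iii) for $\cU'$. Start with $q_0=q$ and $F_0=F$. In round $j$, we have $q_j\in\PP_{\beta_j}$, a finite set $F_j\subseteq\dom q_j$, and the earlier moves $k_0,\ldots,k_{j-1}$ of Player II. The induction hypothesis gives $q_{j+1}\leq_{F_j,n+j}q_j$ in $\PP_{\beta_{j+1}}$, extending $p\res\beta_{j+1}$, and a set
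\[K_j\in\cU'\quad\text{with}\quad a\cup\{k_0,\ldots,k_{j-1}\}\subseteq K_j,\]
such that $q_{j+1}$ follows $K_j$ on $S\cap[\beta_j,\beta_{j+1})$. Using Lemma~\ref{lem:fusion}(i) and bookkeeping for the sets $F_j$, we also arrange the hypotheses of Lemma~\ref{lem:fusion}(ii). Player I plays $K_0\cap\ldots\cap K_j$.

There is a play in which $K=a\cup\{k_j:j\in\omega\}$ belongs to $\cU'$. By construction, $K\subseteq K_j$ for all $j$. The fusion $r$ of the $q_j$ is then as required.
\end{proof}

\subsection{Destroying the unwanted $P$-points}

The final step adapts the argument that Chodounsk\'y, Guzm\'an and Verner \cite{CGV} gave for products of Silver forcing.

\begin{prop}\label{prop:kill}
$\PP$ forces that there are no unwanted $P$-points.
\end{prop}

\begin{proof}
Suppose that $p$ forces $\dot\cV$ to be an unwanted $P$-point. We build an increasing chain of closed sets $J_\xi\supseteq\dom p$, $\xi<\omega_1$, each of size at most $\aleph_1$. Given $J_\xi$, fix $\aleph_1$ names enumerating the reals of $\VV[G_{J_\xi}]$. For each name, fix a maximal antichain below $p$ whose members decide whether the real is in $\dot\cV$ and whether it codes a sequence of elements of $\dot\cV$. In the latter case they should also read the digits of a pseudo-intersection in $\dot\cV$. Put the domains of all these conditions into $J_{\xi+1}$.

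Let $J=\bigcup_\xi J_\xi$. Every real of $\VV[G_J]$ lies in some $\VV[G_{J_\xi}]$. Hence $p$ forces that $\dot\cV\cap\VV[G_J]$ belongs to $\VV[G_J]$ and is an unwanted $P$-point there. Let $\dot\cW$ be a $\PP_J$-name for it, taking the default value if $p\notin G_J$.

For $\aleph_2$ many $\alpha$ with $(M_\alpha,\dot\cW_\alpha)=(J,\dot\cW)$, choose an extension of $p$ deciding the $\dot\cV$-limit of $\dot x_\alpha$. By Lemma~\ref{lem:basic}(iii), there are $q\leq p$, distinct such $\alpha_n$, and $i_n\in2$, such that $q$ forces
\[\dot B_n:=\{m:\dot x_{\alpha_n}(m)=i_n\}\in\dot\cV\quad\text{for all }n.\]
By bounding, we may assume that $q$ forces $\dot Z:=\bigcap_n(\dot B_n\cup f(n))\in\dot\cV$ for some $f\in{}^\omega\omega\cap\VV$.

Work in $\VV[G_J]$, where $q\res J\in G_J$, and let $\varphi_n=q(\alpha_n)$. Choose $Y\in\cW$ and a strictly increasing $g\geq f$ such that $Y\cap g(0)=\varnothing$ and $Y\setminus g(n)\subseteq A_0(\varphi_n)$ for all $n$. The two sets
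\[Y^b=\bigcup_n\{m\in Y\cap[g(n),g(n+1)):\varphi_n(b,0,0,\ldots)(m)\neq i_n\},\qquad b\in2,\]
partition $Y$. Fix $b$ with $Y^b\in\cW$. Let $s_n$ be an initial segment of $(b,0,0,\ldots)$ so long that $\varphi_n*s_n$ decides the generic real below $g(n+1)$.

Since $M_{\alpha_n}=J$, replacing each $q(\alpha_n)$ by a name for $\varphi_n*s_n$ yields a condition below $q$. It forces that $\dot Z$ is disjoint from $Y^b\in\dot\cV$, a contradiction.
\end{proof}

Item (1) of the Main Theorem now follows from Lemma~\ref{lem:basic}, Theorem~\ref{thm:preserve} and Proposition~\ref{prop:kill}, together with Facts~\ref{fact:ramsey}(i) and~\ref{fact:preserve}.

\section{The number of $P$-points}\label{sec:P}

We turn to item (2). We must now also destroy the $P$-points lying strictly above members of $\cR$, and we must destroy $2^{\aleph_1}$ many $P$-points in $\omega_2$ steps.

\subsection{Intersecting families}

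For a finite set $I$, let $\mu_p$ be the measure on $\mathcal P(I)$ that includes each point independently with probability $p$. For $\cG\subseteq\mathcal P(I)$, the \emph{total influence} at $p$ is the sum, over $i\in I$, of the probability that toggling $i$ changes membership in $\cG$. We use two results.
\begin{itemize}
\item The Margulis--Russo formula: if $\cG$ is upward closed, its total influence is $\frac{d}{dp}\mu_p(\cG)$.
\item Friedgut's junta theorem \cite{Fr}: for every $\delta>0$ there is $N$ such that, if $p\in[\frac14,\frac12]$ and $\cG$ has total influence at most $4$ at $p$, then $\mu_p(\cG\triangle\cG')\leq\delta$ for some $\cG'$ depending on at most $N$ points of $I$.
\end{itemize}
Both are stated in \cite[\S2]{FKN}. The proof of the next lemma follows the method of Dinur and Friedgut \cite{DF}. A family is \emph{intersecting} if any two of its members, possibly equal, meet.

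\begin{lem}\label{lem:junta}
For every $d\geq1$ there is $N$ with the following property. If $I$ is finite and $\cG\subseteq\mathcal P(I)$ is upward closed and intersecting, then there is a partition $I=J\cup P_1\cup\ldots\cup P_{4d}$ such that $|J|\leq N$ and no union of $d$ of the sets $P_r$ lies in $\cG$.
\end{lem}

\begin{proof}
We first show that for $\eps,\gamma\in(0,1)$ there is $N(\eps,\gamma)$ such that every upward closed $\cG$ with $\mu_{1/4}(\cG)\geq\eps$ admits a set $J$ with $|J|\leq N(\eps,\gamma)$ and
\begin{equation}\label{eq:boost}
\mu_{1/2}\{A\subseteq I\setminus J:A\cup J\in\cG\}>1-\gamma.
\end{equation}
The total influence is at most $4$ at some $p\in[\frac14,\frac12]$. Apply Friedgut's theorem with $\delta=\eps\gamma/3$, and let $J$ be the set on which $\cG'$ depends. Then $\mu_p(\cG')\geq\eps/2$ and $\mu_p(\cG'\setminus\cG)\leq\delta$. So, conditioned on some trace on $J$, the family $\cG$ has $\mu_p$-measure greater than $1-\gamma$. Monotonicity gives \eqref{eq:boost}.

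Now let $\eps=2^{-4d}$, $N_0=N(\eps,\frac12)$, $\gamma=2^{-N_0-1}$ and $N=N(\eps,\gamma)$. We claim that there is $J$ with $|J|\leq N$ such that $\cG\cap\mathcal P(I\setminus J)$ has $\mu_{1/4}$-measure less than $\eps$ in $\mathcal P(I\setminus J)$. If $J=\varnothing$ fails, take $J$ as in \eqref{eq:boost}. If this also fails, apply the first paragraph to $\cG\cap\mathcal P(I\setminus J)$, with $\frac12$ in place of $\gamma$, to get $J'\subseteq I\setminus J$ of size at most $N_0$.

Let $I'=I\setminus(J\cup J')$. More than half of the sets $A\subseteq I'$ satisfy $(I'\setminus A)\cup J'\in\cG$. By the choice of $\gamma$, more than half satisfy $A\cup J\in\cG$. Thus $\cG$ has two disjoint members, which proves the claim.

Finally, partition $I\setminus J$ uniformly at random into $4d$ pieces. Each union of $d$ pieces has distribution $\mu_{1/4}$, and there are fewer than $1/\eps$ such unions.
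\end{proof}

\begin{prop}\label{prop:section}
Let $\cU$ be a Ramsey ultrafilter, and let $\cC$ be a countable set of $P$-points, none isomorphic to $\cU$. Let $\Sigma_m$ be nonempty finite sets, and let $c_n:\prod_m\Sigma_m\to2$ be continuous maps. Then there are $A^*\in\bigcap\cC$, $B\in\cU$, $b\in2$ and a continuous map $\psi:\prod_{m\in A^*}\Sigma_m\to\prod_m\Sigma_m$ such that
\[\psi(\eta)\res A^*=\eta\quad\text{and}\quad c_n(\psi(\eta))=b\qquad\text{for all $\eta$ and all $n\in B$}.\]
\end{prop}

\begin{proof}
Let $\cC_0$ consist of those $\cW\in\cC$ for which $\pi_\cW(\cW)=\cU$ for some finite-to-one $\pi_\cW$. We read $\bigcap\varnothing$ as $\mathcal P(\omega)$. Choose finite intervals $I_n$ with $\min I_n\to\infty$, such that $c_n$ depends only on the coordinates up to $\max I_n$ and, for each $\cW\in\cC_0$, we have $\pi_\cW^{-1}\{n\}\subseteq I_n$ for almost all $n$. The $I_n$ are pairwise disjoint on some $B_0\in\cU$. From now on $n$ ranges over $B_0$. For all $\cW\in\cC_0$ and $B\in\cU$, we have $\bigcup_{n\in B}I_n\in\cW$.

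A \emph{stem} is an element $s$ of some $\prod_{m<l}\Sigma_m$. If $|s|\leq\min I_n$, call $C\subseteq I_n$ \emph{$(s,n,b)$-free} if for every $\eta\in\prod_{m\in C}\Sigma_m$ there is $x\supseteq s\cup\eta$ with $c_n(x)=b$. Call $s$ \emph{$b$-good} if there are $A_s\in\bigcap\cC_0$ and $B_s\in\cU$ such that $A_s\cap I_n$ is $(s,n,b)$-free for all $n\in B_s$.

\begin{claim}
Every stem $s$ is $0$-good or $1$-good.
\end{claim}

If $\cC_0$ is empty, take $A_s=\varnothing$. Otherwise, let $\cC_0=\{\cW_j:j\in\omega\}$. For large $n$, let $\cG_n$ be the family of subsets of $I_n$ that are $(s,n,b)$-free for neither $b$. It is upward closed. It is also intersecting: on two disjoint members, we could combine an assignment excluding the color $0$ with one excluding the color $1$.

Fix $d$, and partition each $I_n$ into $J_n,P_{n,1},\ldots,P_{n,4d}$ by Lemma~\ref{lem:junta}. No $\cW_j$ contains $\bigcup_nJ_n$. Otherwise, since the sizes of the $J_n$ are bounded, it would contain a selector for the $I_n$, and so be isomorphic to $\cU$. Hence each $\cW_j$ contains some $\bigcup_nP_{n,r}$. Taking a union of $d$ such sets, we get $A^d\in\bigcap_{j<d}\cW_j$ with $A^d\cap I_n\notin\cG_n$ for all $n$ under consideration.

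Let $Z_j\in\cW_j$ be a pseudo-intersection of $\{A^d:d>j\}$. Choose $d(n)\to\infty$ so slowly that, for large $n$, we have $Z_j\cap I_n\subseteq A^{d(n)}$ for all $j<d(n)$. Then $A_s=\bigcup_n(A^{d(n)}\cap I_n)$ belongs to every $\cW_j$. For large $n$, the set $A_s\cap I_n$ is free for some color, and this color is constant on a set in $\cU$. This proves the claim.

Initial segments of $b$-good stems are $b$-good. So either all stems are $0$-good, or some stem has only $1$-good extensions. Fix $s_0$ and $b$ such that every $s\supseteq s_0$ is $b$-good. By Fact~\ref{fact:intersection}, the sets $A_s$ have a pseudo-intersection $A\in\bigcap\cC_0$. The sets $B_s$ have a pseudo-intersection $B_1\in\cU$.

For large $n\in B_1$, let $l(n)$ be the largest $l\in[|s_0|,\min I_n]$ such that $A\cap I_n$ is $(s,n,b)$-free for all $s\supseteq s_0$ of length $l$. Then $l(n)\to\infty$, so the intervals $L_n=[l(n),\max I_n]$ are pairwise disjoint on a set in $\cU$. No $\cW\in\cC\setminus\cC_0$ has $\cU$ as a finite-to-one image, and $\cU$ is a $P$-point. Hence this set has a subset $B\in\cU$ with $\bigcup_{n\in B}L_n\notin\cW$ for all such $\cW$. It follows that
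\[A^*=\Bigl([|s_0|,\omega)\setminus\bigcup_{n\in B}L_n\Bigr)\cup\bigcup_{n\in B}(A\cap I_n)\]
belongs to $\bigcap\cC$.

Define $\psi(\eta)$ from left to right. Begin with $s_0$, and copy $\eta$ outside the intervals $L_n$, $n\in B$. On reaching $L_n$ with the stem $s$, use freeness to fill in $L_n$ consistently with $\eta$ so that $c_n$ takes the value $b$. This choice can be made to depend only on $s$ and $\eta\res I_n$, so $\psi$ is continuous.
\end{proof}

\subsection{Destroying all unwanted $P$-points at once}

We use a variant of the forcing notions of \cite[Ch.\,VI, \S4 and Ch.\,XVIII, \S4]{Sh}. Let $\Delta=\{(m,j):j<m<\omega\}$.

\begin{defn}
Let $\cF$ be a non-meager $P$-filter. A condition in $\mathbb S(\cF)$ is a pair $(R,\varphi)$ such that
\begin{itemize}
\item $R\subseteq\Delta$, and each row $\{m:(m,j)\in R\}$ belongs to $\cF$;
\item $\varphi:2^R\to2^\Delta$ is continuous, and $\varphi(\eta)\res R=\eta$ for all $\eta$.
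\end{itemize}
We put $(R',\varphi')\leq(R,\varphi)$ if $R'\subseteq R$ and $\ran\varphi'\subseteq\ran\varphi$. If $E\subseteq R$ has finite rows and $s\in2^E$, then $(R,\varphi)*s$ is the condition $(R\setminus E,\ \eta\mapsto\varphi(s\cup\eta))$. The generic point of $2^\Delta$ is denoted by $\dot x$.
\end{defn}

\begin{lem}\label{lem:S}~
\begin{enumerate}[label=(\roman*)]
\item $\mathbb S(\cF)$ is proper and ${}^\omega\omega$-bounding. For each name for a real, densely many $(R,\varphi)$ force it to be a ground model continuous function of $\dot x\res R$.
\item No $P$-point includes $\cF$ in any ${}^\omega\omega$-bounding extension that contains an $\mathbb S(\cF)$-generic filter.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $N$ be a countable elementary submodel containing a condition $p$, and let $\langle D_k\rangle$ list the open dense sets in $N$. We describe a strategy for Player I in the game of Fact~\ref{fact:pgame}. In round $k$ he has a finite set $E_k\subseteq\Delta$ and conditions $p_s=(R_s,\varphi_s)\in D_k\cap N$, for $s\in2^{E_k}$. Each $p_s$ forces $s\subseteq\dot x$ and decides the first $k$ digits of $\dot x$. He starts with $E_0=\varnothing$ and $p_\varnothing\leq p$. He plays
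\[A_k=\{m:\{m\}\times(k+1)\subseteq R_s\text{ for all }s\in2^{E_k}\}.\]
Given the answer $a_k$, he sets $E_{k+1}=E_k\cup(a_k\times(k+1))$. For $s\subseteq s'\in2^{E_{k+1}}$, he chooses $p_{s'}\leq p_s*(s'\setminus s)$.

Take a play with $\bigcup_ka_k\in\cF$. Let $R=\bigcup_kE_k$, and let $\varphi(\eta)$ be the unique point of $\bigcap_k\ran\varphi_{\eta\res E_k}$. Then $q=(R,\varphi)$ is a condition, and $q*s\leq p_s$ for all $s\in2^{E_k}$. For each $k$, these conditions $q*s$ form a finite maximal antichain below $q$. All the assertions follow.

(ii) Suppose that $\cV\supseteq\cF$ is a $P$-point in such an extension. Some $b\in2$ equals $\lim_{m\to\cV}x(m,j)$ for infinitely many $j$. By bounding, there is a ground model interval partition $\langle K_n\rangle$ with such a $j$ in each interval. Then
\[B_n=\{m:x(m,j)=b\text{ for some }j\in K_n\cap m\}\in\cV.\]
Hence $Z=\bigcap_n(B_n\cup f(n))\in\cV$ for some ground model $f$.

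It suffices to show that, for fixed $b$, $\langle K_n\rangle$ and $f$, densely many conditions force $Z$ to be disjoint from a member of $\cF$. Given $(R,\varphi)$, choose $Y\in\cF$ and a strictly increasing $g\geq f$ with $Y\cap g(0)=\varnothing$ and $(Y\setminus g(n))\times K_n\subseteq R$. The set
\[E=\bigcup_n\bigl(Y\cap[g(n),g(n+1))\bigr)\times K_n\]
has finite rows. Assigning the value $1-b$ on all of $E$ forces $Y\cap Z=\varnothing$.
\end{proof}

Assume \textsf{CH}, and let $\mathcal B$ be the set of $P$-points that are not isomorphic to any member of $\cR$. This set is nonempty, since there are $P$-points that are not Ramsey.

\begin{defn}
The forcing $\HH$ consists of the pairs $(Y,\cC)$, where $\cC\subseteq\mathcal B$ is countable and nonempty and $Y\in\bigcap\cC$. We put $(Y',\cC')\leq(Y,\cC)$ if $Y'\subseteq^*Y$ and $\cC'\supseteq\cC$. Let $\dot\cF$ name the filter generated by the first coordinates of the conditions in the generic filter.
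\end{defn}

\begin{lem}\label{lem:H}~
\begin{enumerate}[label=(\roman*)]
\item $\HH$ is $\sigma$-closed and forces that $\dot\cF$ is a non-meager $P$-filter.
\item $\HH$ forces that every $\cW\in\mathcal B$ has an isomorphic copy that includes $\dot\cF$.
\item Every $\cU\in\cR$ generates an ultrafilter after forcing with $\HH*\mathbb S(\dot\cF)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) If the conditions $(Y_n,\cC_n)$ descend, then each member of $\bigcup_n\cC_n$ contains every $Y_n$. So Fact~\ref{fact:intersection} gives a lower bound. It follows that $\dot\cF$ is a $P$-filter. By the same fact, $Y$ can always be shrunk to miss infinitely many intervals of a given partition.

(ii) Given $(Y,\cC)$, add to $\cC$ an isomorphic copy of $\cW$ that contains $Y$.

(iii) Work in the extension by $\HH$. By Lemma~\ref{lem:S}(i), it suffices to consider a condition $(R,\varphi)$ forcing $\dot A=\{n:c_n(\dot x\res R)=1\}$, where the maps $c_n$ are continuous. The set $R$ and the sequence $\langle c_n\rangle$ lie in the ground model. Write $2^R=\prod_m\Sigma_m$, where $\Sigma_m=2^{R\cap(\{m\}\times\omega)}$.

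For any $(Y,\cC)\in\HH$, Proposition~\ref{prop:section} provides $A^*$, $B$, $b$ and $\psi$, and $(Y\cap A^*,\cC)$ is a stronger condition. By density, there are such objects with $A^*\in\cF$. Then $(R\cap(A^*\times\omega),\varphi\circ\psi)$ is a condition below $(R,\varphi)$. It forces $B$ to be contained in $\dot A$ or disjoint from $\dot A$.
\end{proof}

Since $\HH$ may be large, we obtain the chain condition from Shelah's $\aleph_2$-p.i.c. A forcing has this property provided the following holds: whenever $N_0,N_1$ are countable elementary submodels containing it, $h:N_0\to N_1$ is an isomorphism fixing $N_0\cap N_1$, and $p\in N_0$, some $N_0$-generic $q\leq p$ forces $r\in\dot G\leftrightarrow h(r)\in\dot G$ for all conditions $r\in N_0$.

Proper forcings of size $\aleph_1$ have the $\aleph_2$-p.i.c. Under \textsf{CH}, a countable support iteration of length $\omega_2$ of forcings with the $\aleph_2$-p.i.c.\ is $\aleph_2$-c.c., and its proper initial segments preserve \textsf{CH} (see \cite[Ch.\,VIII, \S2]{Sh} or \cite[\S5.4]{Ab}).

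To see that $\HH$ has the property, take a descending sequence $(Y_n,\cC_n)$ below $p$ that is generic over $N_0$. Since $h$ fixes reals, the pairs $(Y_n,\cC_n\cup h(\cC_n))$ form a descending sequence in $\HH$. Any lower bound serves as $q$.

\begin{proof}[Proof of item (2) of the Main Theorem]
Iterate $\HH*\mathbb S(\dot\cF)$ with countable support for $\omega_2$ steps. At each step, define $\HH$ from the ultrafilters generated by the members of $\cR$. Countable support limits preserve properness and bounding \cite{Sh}, as well as the property that a given $P$-point generates an ultrafilter \cite[Theorem 4.1]{BS}. So, by Lemma~\ref{lem:H}(iii) and Fact~\ref{fact:preserve}, the members of $\cR$ generate Ramsey ultrafilters at all stages up to $\omega_2$, and non-isomorphic members stay non-isomorphic. The iteration is $\aleph_2$-c.c., the intermediate models satisfy \textsf{CH}, and each step adds a real. Hence $\mathfrak c=\aleph_2$.

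Suppose that $\cV$ is a $P$-point in the final model that is not isomorphic to any of the generated ultrafilters. By the usual closure argument, as in Proposition~\ref{prop:kill}, there is $\delta<\omega_2$ of cofinality $\omega_1$ such that $\cW=\cV\cap\VV[G_\delta]$ belongs to $\VV[G_\delta]$ and is a $P$-point there. If a permutation mapped $\cW$ onto an ultrafilter including some $\cU\in\cR$, it would map $\cV$ onto the ultrafilter generated by $\cU$. Thus $\cW\in\mathcal B$ at stage $\delta$.

By Lemma~\ref{lem:H}(ii), the filter added at stage $\delta$ is contained in $\pi(\cW)\subseteq\pi(\cV)$ for some permutation $\pi$. This contradicts Lemma~\ref{lem:S}(ii).
\end{proof}

\section{Closing Remarks and Questions}

All our models satisfy $\mathfrak d=\aleph_1$, so they contain $2^{\mathfrak c}$ many $Q$-points by a theorem of Mill\'an \cite{Mi}. If $\cR\neq\varnothing$, they also satisfy $\mathfrak u=\aleph_1$.

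When $\cR$ is a singleton, all $P$-points in the model for item (1) are nearly coherent. That construction makes no attempt to remove the $P$-points strictly above the surviving Ramsey ultrafilter, and we do not know whether the two parts of the Main Theorem can be combined.

\begin{question}
Is it consistent that there is a unique $P$-point and $\mathfrak c>\aleph_2$?
\end{question}

The assumption $\operatorname{cf}(\lambda)>\aleph_1$ was needed in the bookkeeping of Section~\ref{sec:large}.

\begin{question}
Is it consistent that there is a unique Ramsey ultrafilter and $\operatorname{cf}(\mathfrak c)=\aleph_1$?
\end{question}

\end{document}
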